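\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Orb}{Orb}

\title{Generic inclusions of $C^*$-algebras and selflessness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every separable selfless C*-algebra admits a selfless inclusion of the Jiang--Su algebra, as conjectured by Kunnawalkam Elayavalli. In fact, any nuclear selfless subalgebra becomes selflessly included after a generic approximately inner perturbation. A second genericity theorem shows that all unital, separable, simple, infinite dimensional C*-algebras have the same injective envelope. It also proves Ozawa's nuclear embedding conjecture for every separable exact C*-algebra that is prime or antiliminal.
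\end{abstract}
\maketitle

\section{Introduction}

A C*-probability space is \emph{selfless}, in the sense of Robert \cite{Rob25}, when its ultrapower contains nontrivial elements that are free from it in norm. The notion was used in \cite{AGKEP} to prove strict comparison for $C_r^*(\F_2)$, and its scope was greatly widened by Ozawa \cite{Oza25}. It is now known to single out the purely infinite simple C*-algebras and the simple, infinite dimensional, monotracial C*-algebras with strict comparison by the trace \cite{Rob25,Oza25,Gou26,Rob26}. Hayes, Kunnawalkam Elayavalli, Patchell, and Robert \cite{HKEPR} call an inclusion $B\subset (A,\rho)$ selfless when the free elements can be found in the ultrapower of $B$. Every intermediate C*-algebra is then selfless, so the inclusion is C*-irreducible in the sense of R{\o}rdam \cite{Ror23}.

By Popa's free independence theorem \cite{Pop95}, selfless inclusions are C*-algebraic counterparts of irreducible subfactors. The examples found so far use special features of the larger algebra: $\cZ$-stability, pure infiniteness, a free product decomposition, or an underlying group \cite{HKEPR,GKEPT,BF26,Oml26}. Irreducible subfactors, by contrast, are always available. Popa showed in \cite{Pop81} that every separable II$_1$ factor contains an irreducible hyperfinite one. Kunnawalkam Elayavalli conjectured in \cite{KE26} that the same holds for selfless C*-algebras, with the Jiang--Su algebra $\cZ$ in place of the hyperfinite factor. We prove this conjecture.

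\begin{theorem}[Corollary \ref{cor:Z}]\label{thm:main1}
Every separable selfless C*-algebra $A$ contains a unital copy of $\cZ$ such that $\cZ\subset (A,\rho)$ is a selfless inclusion for some state $\rho$. If $A$ has a tracial state, then $\rho$ is that trace.
\end{theorem}

This applies, for instance, to $C_r^*(\F_n)$ and to the reduced free unitary quantum groups of \cite{HKEPR}. As in Popa's theorem, separability is necessary. In the purely infinite case the state cannot be prescribed (Example \ref{ex:sharp}).

Theorem \ref{thm:main1} is an instance of a general phenomenon. Given a unital inclusion $B\subset A$ of separable C*-algebras, let $\Orb(B,A)$ be the Polish space of embeddings $B\to A$ that are approximately unitarily equivalent to the inclusion map. A property holds for \emph{generic} $\phi$ if it holds on a dense $G_\delta$ subset of this space. We write $I(A)$ for Hamana's injective envelope \cite{Ham79}.

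\begin{theorem}[Theorems \ref{thm:simple} and \ref{thm:selfless}, Lemma \ref{lem:essential}]\label{thm:main2}
Let $B\subset A$ be a unital inclusion of separable, simple, infinite dimensional C*-algebras. The following hold for generic $\phi\in\Orb(B,A)$.
\begin{enumerate}[(i)]
\item If $A$ and $B$ are selfless, and $B$ is nuclear or purely infinite, then $\phi(B)\subset (A,\rho)$ is selfless for some state $\rho$.
\item If $A$ has strict comparison or is purely infinite, then $\phi(B)\subset A$ is C*-irreducible and $\phi$ extends to a *-isomorphism $I(B)\cong I(A)$.
\end{enumerate}
\end{theorem}

Part (ii) requires no nuclearity, and it has consequences outside the theory of selflessness. Ozawa conjectured in \cite{Oza07} that every exact C*-algebra $A$ is contained in a nuclear C*-subalgebra of $I(A)$. He verified this for $C_r^*(\F_n)$, and Kalantar and Kennedy did so for the reduced C*-algebras of all discrete exact groups \cite{KK17}.

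\begin{theorem}[Corollary \ref{cor:unique} and Theorem \ref{thm:ozawa}]\label{thm:main3}
Let $A$ be a unital separable C*-algebra.
\begin{enumerate}[(i)]
\item If $A$ is simple and infinite dimensional, then $I(A)\cong I(\cZ)$.
\item If $A$ is exact, and either prime or antiliminal, then there is a separable nuclear C*-algebra $N$ with $A\subset N\subset I(A)$. If $A$ is also simple and infinite dimensional, one can take $N\cong\cO_2$.
\end{enumerate}
\end{theorem}

We do not settle Ozawa's conjecture for nonseparable algebras, or for non-prime algebras with a nonzero type I ideal.

Let us describe the proof of Theorem \ref{thm:main1}. Suppose that $B\subset A$ are both selfless. The ultrapower of $B$ then contains elements $t_i$ that are free from $B$, but we know nothing about their position relative to $A$. We show that they become free from all of $A$ after conjugation by a unitary $u$ taken from the free product of $B$ with a semicircular system, provided only that the expectation of $u$ onto $B$ vanishes. When $B$ is nuclear, this can be arranged asymptotically with unitaries that almost commute with $B$. Selflessness of $A$ brings these unitaries back into $A$, and Baire's theorem concludes the argument.

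Several ideas are borrowed. The scheme of successive perturbations is modelled on \cite{Pop81}. Certifying freeness by Toeplitz relations is Ozawa's method \cite{Oza25}. Free elements commuting with a subalgebra are the subject of \cite{GJKEPR}. The almost central rotations used for Theorem \ref{thm:main2} (ii) are in the spirit of Kishimoto, Ozawa, and Sakai \cite{KOS03}.

\section{Selfless inclusions and free sequences}

C*-algebras, inclusions, and *-homomorphisms are unital unless stated otherwise; this does not apply to ideals and hereditary subalgebras. We fix a free ultrafilter $\omega$ on $\N$, and we use without comment that an iterated ultrapower is an ultrapower.

Let $B\subset A$, and let $\rho$ be a state on $A$ such that $\rho$ and $\rho|_B$ have faithful GNS representations. The inclusion $B\subset (A,\rho)$ is \emph{selfless} if, for some C*-probability space $C\neq\C$ and some ultrafilter $\cU$, there is a state preserving embedding of the reduced free product $A*C$ into $A^{\cU}$ that fixes $A$ and maps $C$ into $B^{\cU}$. We call $(A,\rho)$ selfless if $A\subset(A,\rho)$ is, and we call $A$ selfless if this holds for some $\rho$. We shall use the following known results.

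\begin{enumerate}
\item[(S1)] If $B\subset(A,\rho)$ is selfless, one can take $C=C_r^*(\F_\infty)$. Moreover, $\rho(a)1\in\overline{\operatorname{co}}\{vav^*:v\in U(B)\}$ for all $a\in A$ \cite[Theorem~2.5]{HKEPR}. Hence any $U(B)$-invariant state on $A$ equals $\rho$. For separable $A$, a diagonal argument allows us to take $\cU=\omega$.
\item[(S2)] If $(A,\rho)$ is selfless, then $A$ is simple and infinite dimensional. If $\rho$ is a trace, then it is the only quasitracial state, and $A$ has strict comparison and stable rank one \cite[Theorem~3.1]{Rob25}; thus $\cZ$ embeds in $A$ \cite[Proposition~6.3.1]{Rob12}. If $\rho$ is not a trace, then $A$ is purely infinite \cite{Rob25,Gou26}; thus $\cZ\subset\cO_\infty\subset A$.
\item[(S3)] The algebra $\cZ$ is selfless with respect to its trace. A purely infinite simple C*-algebra is selfless with respect to each of its states \cite[Theorem~3]{Oza25}.
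\end{enumerate}

Let $\rho$ be an arbitrary state on a C*-algebra $D$. Denote by $\cT(D,\rho)$ the universal C*-algebra generated by $D$ and isometries $\ell_1,\ell_2,\ldots$ subject to
\begin{equation}\label{eq:toeplitz}
\ell_i^*d\ell_j=\delta_{ij}\rho(d)1\qquad (d\in D).
\end{equation}
Put $s_i=\ell_i+\ell_i^*$ and $\cS(D,\rho)=C^*(D,s_1,s_2,\ldots)$. By a \emph{word} we mean a product
\[
d_0\ell_{i_1}d_1\cdots\ell_{i_m}\,d\,\ell_{j_n}^*\cdots d_1'\ell_{j_1}^*d_0',\qquad m+n\geq1,
\]
with coefficients in $D$. The words and $D$ together span a dense subspace of $\cT(D,\rho)$.

We recall some standard facts; see \cite{Pim97} and \cite[Sections 4.6--4.8]{BO08}. Let $H_\rho$ be the GNS space of $\rho$, and let $D$ act faithfully on $H$. Then $\cT(D,\rho)$ acts faithfully on the Fock space
\[
\bigoplus_{n\geq0}(H_\rho\otimes\ell^2)^{\otimes n}\otimes H.
\]
Compression to $H$ gives a conditional expectation $E\colon\cT(D,\rho)\to D$ whose kernel is the closed span of the words. It satisfies $E(d\ell_iy)=E(y\ell_i^*d)=0$ for all $d\in D$ and $y\in\cT(D,\rho)$. If $D\subset D_1$ and $\rho_1$ extends $\rho$, then
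\begin{equation}\label{eq:inclusion}
\cT(D,\rho)\subset\cT(D_1,\rho_1),
\end{equation}
because the Fock space of $D$ sits in that of $D_1$ as a subspace reducing $D$ and the $\ell_i$. Finally, if $\rho$ has a faithful GNS representation, then $(\cS(D,\rho),\rho E)$ is the reduced free product of $(D,\rho)$ with a countable free semicircular system.

\begin{definition}
A sequence $(t_i)$ of self-adjoint elements in a C*-algebra $Q\supset D$ is \emph{free from} $(D,\rho)$ if there is a *-homomorphism $\cS(D,\rho)\to Q$ that fixes $D$ and maps $s_i$ to $t_i$ for all $i$.
\end{definition}

No state on $Q$ appears in this definition. The next lemma shows that none is needed; see \cite{KP26} for other characterizations of selfless inclusions.

\begin{lemma}\label{lem:criterion}
Let $B\subset A$ be separable and simple, and let $\rho$ be a state on $A$. Then $B\subset(A,\rho)$ is selfless if and only if $B^\omega$ contains a sequence that is free from $(A,\rho)$. In that case the map $\cS(A,\rho)\to A^\omega$ can be chosen injective and state preserving.
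\end{lemma}

\begin{proof}
The forward implication and the last assertion follow from (S1), since $C_r^*(\F_\infty)$ contains a free semicircular sequence.

Conversely, let $\theta\colon\cS(A,\rho)\to A^\omega$ fix $A$, with $\theta(s_i)\in B^\omega$ for all $i$. Extend $\rho^\omega\theta$ to a state $\psi$ on $\cT(A,\rho)$. The $\ell_i$ have orthogonal ranges, so $\psi(a\ell_i\ell_i^*a^*)\to0$ for every $a\in A$.

Let $\cT$ be the Toeplitz algebra, with generator $\ell$ and the vacuum state. By \cite[Lemma~12]{Oza25}, the reduced free product $A*\cT$ is universal for the relation $\ell^*a\ell=\rho(a)1$. By the same lemma, its free product state is the only extension of $\rho$ that vanishes on all $a\ell\ell^*a^*$. Let $\kappa_i\colon A*\cT\to\cT(A,\rho)$ fix $A$ and send $\ell$ to $\ell_i$. Then $\psi\kappa_i$ converges to the free product state. Hence the maps $\theta\kappa_i$ induce a state preserving *-homomorphism
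\[
A*C^*(1,\ell+\ell^*)\to(A^\omega)^\omega.
\]
It fixes $A$ and maps $\ell+\ell^*$ into $(B^\omega)^\omega$. It is injective because the free product state has a faithful GNS representation.
\end{proof}

For separable $B\subset A$, the space $\Orb(B,A)$ is the point-norm closure of the set of maps $\Ad v|_B$ with $v\in U(A)$. It is completely metrizable and consists of embeddings.

\section{Selfless inclusions of nuclear C*-algebras}

In the next two lemmas, $B$ is a separable, simple, nuclear, infinite dimensional C*-algebra with a unique tracial state $\tau$. For $\zeta=\sum_i a_i\otimes b_i$ in the algebraic tensor product $B\odot B$, set
\[
\zeta^\dagger=\sum_i b_i^*\otimes a_i^*,\qquad
\Phi_\zeta(x)=\sum_{i,j}\tau(a_i^*xa_j)\,b_i^*b_j\quad(x\in B).
\]

We shall use the matricial form of Glimm's lemma \cite[Proposition~1.7.1]{BO08}. Let $\varphi$ be a state on a separable C*-algebra $D$ such that $\pi_\varphi(D)$ contains no nonzero compact operator. Then every ucp map $D\to M_n$ vanishing on $\ker\pi_\varphi$ is a pointwise limit of maps $x\mapsto[\varphi(a_i^*xa_j)]_{i,j}$ with $a_1,\ldots,a_n\in D$.

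\begin{lemma}\label{lem:symmetric}
The identity of $B$ is a point-norm limit of finite sums of maps of the form $\Phi_\zeta+\Phi_{\zeta^\dagger}$.
\end{lemma}

\begin{proof}
These sums form a convex cone. Let $\Gamma$ be its closure in the space of maps $B\to B^{**}$, for the point-weak* topology. Then $\Gamma$ is again a convex cone. By the Hahn--Banach theorem, it suffices to show that the inclusion $B\to B^{**}$ belongs to $\Gamma$.

Extend $\tau$ normally to $B^{**}$, and let $z\in B^{**}$ be its support, a central projection. By Kaplansky's density theorem, $\Phi_\zeta+\Phi_{\zeta^\dagger}\in\Gamma$ for every $\zeta\in B^{**}\odot B^{**}$.

By Connes' theorem \cite{Con76}, $zB^{**}$ is the hyperfinite II$_1$ factor. Let $(e_{ij})$ be $k\times k$ matrix units in it with $\sum_ie_{ii}=z$, and put $\zeta=\sqrt k\sum_i e_{i1}\otimes e_{1i}$. Then $\zeta^\dagger=\zeta$, and
\[
\Phi_\zeta(x)=k\sum_{i,j}\tau(xe_{ji})e_{ij}
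\]
is the trace preserving expectation of $zx$ onto $\operatorname{span}\{e_{ij}\}$. Letting these matrix algebras increase to $zB^{**}$, we see that $x\mapsto zx$ belongs to $\Gamma$.

By nuclearity, $\mathrm{id}_B$ is a point-norm limit of compositions of ucp maps $\alpha\colon B\to M_n$ and $\beta\colon M_n\to B$. Approximate $\alpha$ by $x\mapsto[\tau(a_i^*xa_j)]$, using Glimm's lemma. The matrix $[\beta(e_{ij})]$ is positive, so we can write $\beta(e_{ij})=\sum_kb_{ki}^*b_{kj}$. It follows that $\mathrm{id}_B$ is a point-norm limit of finite sums of maps $\Phi_\zeta$.

Given $\zeta=\sum_i a_i\otimes b_i$, put $\eta=\sum_ia_i\otimes(1-z)b_i$. Then $\Phi_\eta=(1-z)\Phi_\zeta$, while $\Phi_{\eta^\dagger}=0$ because $\tau(1-z)=0$. Thus $x\mapsto(1-z)x$ belongs to $\Gamma$. Adding the two maps completes the proof.
\end{proof}

\begin{lemma}\label{lem:unitaries}
There are unitaries $u_n\in\cS(B,\tau)$ with $\lim_\omega\|E(u_n)\|=0$ and $\lim_\omega\|[u_n,b]\|=0$ for all $b\in B$.
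\end{lemma}

\begin{proof}
For $\zeta=\sum_i a_i\otimes b_i$ and $y\in\cT(B,\tau)$, write $\zeta\#y=\sum_ia_iyb_i$. The isometries
\[
p_k=\frac{\ell_{2k}+\sqrt{-1}\,\ell_{2k+1}}{\sqrt2},\qquad
q_k=\frac{\ell_{2k}-\sqrt{-1}\,\ell_{2k+1}}{\sqrt2}
\]
together satisfy \eqref{eq:toeplitz}, and $c_k:=p_k+q_k^*$ belongs to $\cS(B,\tau)$. Given $\zeta_1,\ldots,\zeta_m\in B\odot B$, put
\[
L=\sum_k(\zeta_k\#p_k+\zeta_k^\dagger\#q_k).
\]
Then
\[
L^*bL=\sum_k(\Phi_{\zeta_k}+\Phi_{\zeta_k^\dagger})(b),\qquad
L+L^*=\sum_k\big(\zeta_k\#c_k+(\zeta_k\#c_k)^*\big)\in\cS(B,\tau).
\]
Moreover, $E(Ly)=E(yL^*)=0$ for all $y$.

By Lemma \ref{lem:symmetric}, there are elements $L_n$ of this form with $L_n^*bL_n\to b$ for all $b\in B$. They define an isometry $V\in\cT(B,\tau)^\omega$ with $V^*bV=b$. Expanding $(bV-Vb)^*(bV-Vb)$ shows that $V$ commutes with $B$. Also, $E^\omega(V^jV^{*k})=0$ whenever $j+k>0$. So $E^\omega$ restricts to the vacuum state on $C^*(V)$, and therefore
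\[
E^\omega(f(V+V^*))=\int f\,d\mu
\]
for continuous $f$, where $\mu$ is the semicircle law. Take $f(t)=\exp(2\pi\sqrt{-1}\,\mu((-\infty,t]))$, which has integral $0$, and set $u_n=f(L_n+L_n^*)$.
\end{proof}

The following lemma is Blackadar's amalgamation argument \cite{Bla78}, with states added.

\begin{lemma}\label{lem:amalgam}
Let $C\subset C_1$ and $C\subset C_2$, and let $\rho_1,\rho_2$ be states on $C_1,C_2$ that agree on $C$. Then there are representations of $C_1$ and $C_2$ on one Hilbert space that agree on $C$, the first of them faithful, and a unit vector that implements both $\rho_1$ and $\rho_2$.
\end{lemma}

\begin{proof}
Let $K_0$ be the GNS space of the common restriction to $C$. As a $C$-module, the GNS space of $\rho_2$ has the form $K_{-1}\oplus K_0$. Likewise, the direct sum of the GNS space of $\rho_1$ and a faithful $C_1$-module has the form $K_0\oplus K_1$.

Every representation of $C$ is contained in the restriction of a representation of $C_i$. We can therefore choose $C$-modules $K_n$, $n\in\mathbb Z$, inductively so that the action of $C$ extends to $C_1$ on each $K_{2n}\oplus K_{2n+1}$, and to $C_2$ on each $K_{2n-1}\oplus K_{2n}$. Take $\bigoplus_nK_n$ and the cyclic vector of $K_0$.
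\end{proof}

We come to the main step.

\begin{proposition}\label{prop:main}
Let $B\subset A_0\subset A$ be separable, with $A_0\subset(A,\rho)$ a selfless inclusion. Suppose that $B$ is nuclear, that $\tau=\rho|_B$ is a trace, and that $(B,\tau)$ is selfless. Then there exist an ultrafilter $\cU$, a state $\rho'$ on $A$, a unitary $u\in B'\cap A_0^{\cU}$, and a sequence $(t_i)$ in $B^{\cU}$ such that $(ut_iu^*)$ is free from $(A,\rho')$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:criterion}, there is a state preserving embedding $\cS(B,\tau)\to B^\omega$ fixing $B$. Let $t_i$ be the image of $s_i$. Apply Lemma \ref{lem:amalgam} to $(A^\omega,\rho^\omega)$ and $(\cT(B,\tau),\tau E)$ over $\cS(B,\tau)$. We obtain a C*-algebra $D\supset A^\omega$, a state $\tilde\rho$ on $D$ extending $\rho^\omega$, and elements $T_i\in D$ such that
\[
T_i+T_i^*=t_i,\qquad T_i^*bT_j=\delta_{ij}\tau(b)1,\qquad\tilde\rho(b^*T_iT_i^*b)=0\qquad(b\in B).
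\]

We now work in $\cT(D,\tilde\rho)$. From here on, $\ell_1,\ell_2,\ldots$ denote its generating isometries, which are distinct from the $T_i$. By \eqref{eq:inclusion},
\[
\cT(B,\tau)\subset\cT(A,\rho)\subset\cT(A^\omega,\rho^\omega)\subset\cT(D,\tilde\rho).
\]
Since $\|T_i^*b\ell_j\|^2=\tilde\rho(b^*T_iT_i^*b)$, we have
\begin{equation}\label{eq:orth}
T_i^*b\ell_j=0\qquad(b\in B).
\end{equation}
We claim that, for all $a\in A$ and all $x,y\in\cT(B,\tau)$ with $E(x)=E(y)=0$,
\begin{equation}\label{eq:claim}
T_i^*x^*ayT_j=\delta_{ij}\,\rho E(x^*ay)1.
\end{equation}

It suffices to check this when $x$ and $y$ are words with coefficients in $B$. If one of them contains some $\ell_k^*$, then it ends in a factor $\ell_{k'}^*b$. The left side of \eqref{eq:claim} then vanishes by \eqref{eq:orth}, and the right side vanishes as well. Otherwise,
\[
x=b_0\ell_{i_1}\cdots\ell_{i_m}b_m,\qquad y=b_0'\ell_{j_1}\cdots\ell_{j_n}b_n',\qquad m,n\geq1.
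\]
The middle factor $\ell_{i_1}^*b_0^*ab_0'\ell_{j_1}$ of $x^*ay$ is a scalar, so $a$ disappears from the product. Continuing to apply \eqref{eq:toeplitz}, we find that $x^*ay$ is an element of $B$ if $m=n$. It is a word beginning with some $b\ell_k$ if $m<n$, and a word ending in some $\ell_k^*b$ if $m>n$, where $b\in B$. In the first case \eqref{eq:claim} follows from $T_i^*bT_j=\delta_{ij}\tau(b)1$. In the other two cases both sides vanish. This proves the claim.

Let $u_n\in\cS(B,\tau)$ be as in Lemma \ref{lem:unitaries}, and let $u=(u_n)\in\cT(D,\tilde\rho)^\omega$. This unitary commutes with $B$, and it is also represented by the sequence $(u_n-E(u_n))$. Define a state on $A$ by $\rho'(a)=\lim_\omega\rho E(u_n^*au_n)$. By \eqref{eq:claim},
\[
(uT_iu^*)^*a(uT_ju^*)=\delta_{ij}\rho'(a)1\qquad(a\in A).
\]
The universal property of $\cT(A,\rho')$ shows that $(ut_iu^*)$ is free from $(A,\rho')$. This statement no longer involves the $T_i$, and it holds in the subalgebra $\cS(A^\omega,\rho^\omega)^\omega$.

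It remains to return to $A$. In $\cT(A,\rho)^\omega$, the constant sequences $\ell_i$ satisfy \eqref{eq:toeplitz} relative to $(A^\omega,\rho^\omega)$. This gives a *-homomorphism $\cS(A^\omega,\rho^\omega)\to\cS(A,\rho)^\omega$. By Lemma \ref{lem:criterion}, there is also a *-homomorphism $\cS(A,\rho)\to A^\omega$ that fixes $A$ and sends each $s_i$ into $A_0^\omega$. Together they yield
\[
\cS(A^\omega,\rho^\omega)^\omega\to(\cS(A,\rho)^\omega)^\omega\to((A^\omega)^\omega)^\omega=:A^{\cU}.
\]
This map fixes $A$, sends each $t_i$ into $B^{\cU}$, and sends $u$ into $B'\cap A_0^{\cU}$. The images of $u$ and the $t_i$ are as required.
\end{proof}

\begin{theorem}\label{thm:nuclear}
Under the hypotheses of Proposition \ref{prop:main}, for generic $\phi\in\Orb(B,A_0)$ there is a state $\rho_\phi$ on $A$ such that $\phi(B)\subset(A,\rho_\phi)$ is selfless. If $\rho$ is a trace, then $\rho_\phi=\rho$.
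\end{theorem}

\begin{proof}
Fix a countable dense *-subalgebra of $A$ over $\mathbb Q[\sqrt{-1}]$. Enumerate as $P_1,P_2,\ldots$ the noncommutative polynomials in countably many variables with coefficients in it. For a state $\psi$ on $A$, let $N_k(\psi)$ be the norm of $P_k(s_1,s_2,\ldots)$ in $\cS(A,\psi)$. If $\psi=\lim_\omega\psi_m$, then the relations \eqref{eq:toeplitz} for $\psi$ hold in the ultraproduct of the algebras $\cT(A,\psi_m)$. Hence
\begin{equation}\label{eq:usc}
\lim_{m\to\omega}N_k(\psi_m)\leq N_k(\psi).
\end{equation}

Let $W_m$ be the set of $\phi\in\Orb(B,A_0)$ for which there exist a state $\psi$ on $A$ and self-adjoint $b_i\in B$ of norm at most $2$ such that
\[
\|P_k(\phi(b_1),\phi(b_2),\ldots)\|<N_k(\psi)+\frac1m\qquad(k\leq m).
\]
This set is open. Lift the elements $u$ and $t_i$ of Proposition \ref{prop:main} to unitaries of $A_0$ and to self-adjoint elements of $B$ of norm at most $2$. This shows that the inclusion map lies in the closure of $W_m$. For $v\in U(A_0)$, the proposition applies equally to $vBv^*\subset A_0\subset(A,\rho\circ\Ad v^*)$, so $\Ad v|_B$ also lies in the closure of $W_m$. Thus $W_m$ is dense.

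Let $\phi\in\bigcap_mW_m$, with witnesses $\psi_m$ and $b_i^{(m)}$, and put $\rho_\phi=\lim_\omega\psi_m$. By \eqref{eq:usc}, the elements $(\phi(b_i^{(m)}))_m\in\phi(B)^\omega$ form a sequence that is free from $(A,\rho_\phi)$. By Lemma \ref{lem:criterion}, $\phi(B)\subset(A,\rho_\phi)$ is selfless. The last assertion follows from (S1).
\end{proof}

\begin{corollary}\label{cor:Z}
Let $A$ be a separable C*-algebra.
\begin{enumerate}[(i)]
\item If $A_0\subset(A,\tau)$ is a selfless inclusion and $\tau$ is a trace, then $A_0$ contains a copy of $\cZ$ such that $\cZ\subset(A,\tau)$ is selfless.
\item If $A$ is simple and purely infinite, then there are a copy of $\cZ$ in $A$ and a state $\rho$ such that $\cZ\subset(A,\rho)$ is selfless.
\end{enumerate}
In particular, Theorem \ref{thm:main1} holds.
\end{corollary}

\begin{proof}
In (i), the algebra $A_0$ is selfless, so it contains $\cZ$ by (S2). In (ii), put $A_0=A$, choose a copy of $\cZ$ in $A$, and extend its trace to a state on $A$. In both cases Theorem \ref{thm:nuclear} applies with $B=\cZ$, by (S3). By (S2), the two cases cover all separable selfless C*-algebras.
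\end{proof}

\begin{example}\label{ex:sharp}
The restrictions in these results cannot be removed.

(i) \emph{Separability.} An uncountable tensor power of $M_2$ is selfless \cite{Rob26}. Each of its separable subalgebras has a nontrivial relative commutant. By (S1), no such subalgebra is selflessly included.

(ii) \emph{The choice of state.} Suppose that $\cZ\subset(A,\rho)$ is selfless. The trace of $\cZ$ is amenable, so it extends to a $U(\cZ)$-invariant state on $A$. By (S1), this state is $\rho$. For each positive contraction $b\in\cZ$, the functional $\rho(b\,\cdot\,)$ is therefore positive and dominated by $\rho$. If $\rho$ were pure, it would restrict to a character of $\cZ$. So $\rho$ is not pure, although a purely infinite simple C*-algebra is selfless for every state.

(iii) \emph{Nuclearity.} Let $B=C_r^*(\F_2)\subset A=B\otimes M_2$, and let $\phi=\lim_n\Ad v_n|_B$. The unitaries $v_n^*v_m$ almost commute with $B$ for large $n,m$. Since $\F_2$ is not inner amenable, they are close to $1\otimes M_2$ in the trace norm. By compactness of $U(M_2)$, a subsequence of $(v_n)$ converges in this norm to a unitary $v\in L(\F_2)\otimes M_2$. Then $a\mapsto2\tau(v(1\otimes e_{11})v^*a)$ is a $U(\phi(B))$-invariant state other than $\tau$. By (S1), $\phi(B)\subset A$ is not selfless.
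\end{example}

\section{Relative excision and C*-irreducible inclusions}

We now drop nuclearity. The following is a matricial version of the relative excision of \cite[Definition~3.14]{Ror23}.

\begin{definition}\label{def:excise}
Let $B\subset A$. A ucp map $\psi\colon A\to M_n$ is \emph{$B$-excised} if, for every finite set $F\subset A$ and every $\epsilon>0$, there exist $h\in B_+$ of norm $1$ and $y_1,\ldots,y_n\in B$ such that
\[
\|y_i^*ay_j-\psi(a)_{ij}h^2\|<\epsilon\qquad(a\in F,\ 1\leq i,j\leq n).
\]
\end{definition}

We write $\precsim$ for Cuntz subequivalence. The next statement is formulated so as to cover the nonsimple algebras of Section \ref{sec:injective}.

\begin{proposition}\label{prop:excision}
Let $B\subset A$ be separable. Let $\pi$ and $\sigma$ be irreducible representations of $A$ and $B$, respectively, whose images contain no nonzero compact operator, and with $\ker\sigma\subset\ker\pi$. Assume the following:
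\begin{itemize}
\item[$(*)$] if $b\in B_+$ and $c\in A_+$ satisfy $\sigma(b)\neq0$ and $\pi(c)\neq0$, then there is a nonzero positive $b_1\in\overline{bBb}$ with $b_1\precsim c$ in $A$.
\end{itemize}
Then, for generic $\phi\in\Orb(B,A)$, every ucp map from $A$ to a matrix algebra that vanishes on $\ker\pi$ is $\phi(B)$-excised.
\end{proposition}

\begin{proof}
Fix such a map $\psi\colon A\to M_n$.

\emph{Step 1.} We find positive $h,h'\in B^\omega$ of norm $1$ with $hh'=h'$, together with $y_1,\ldots,y_n\in B^\omega$ and $x_1,\ldots,x_n\in A^\omega$, such that
\begin{equation}\label{eq:three}
y_i^*by_j=\psi(b)_{ij}h^2,\qquad x_i^*ax_j=\psi(a)_{ij}h^2,\qquad y_i^*bx_j=0
\end{equation}
for all $a\in A$ and $b\in B$. It suffices to achieve \eqref{eq:three} in $A$ up to $\epsilon$, for $a$ and $b$ in finite sets $F\subset A$ and $G\subset B$ containing $1$.

Let $\varphi$ and $\chi$ be vector states of $\pi$ and $\sigma$. By Glimm's lemma, there are $a_i\in A$ and $d_i\in B$ with
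\[
|\varphi(a_i^*aa_j)-\psi(a)_{ij}|<\epsilon/2,\qquad|\chi(d_i^*bd_j)-\psi(b)_{ij}|<\epsilon/2\qquad(a\in F,\ b\in G).
\]
Keep these elements fixed, and let $R$ be the finite set of products $d_i^*ba_j$ with $b\in G$. Let $0<\delta<1$. Below, $\approx$ denotes an error in norm that tends to $0$ with $\delta$.

By excision of pure states \cite[Proposition~2.2]{AAP86}, there is a positive contraction $e\in B$ with $\chi(e)=1$ and $ed_i^*bd_je\approx\chi(d_i^*bd_j)e^2$ for $b\in G$. Let $B_e$ be the hereditary subalgebra of $B$ generated by $(e-1+\delta)_+$. Then $\sigma(B_e)$ is nonzero. It is infinite dimensional, since otherwise it would contain a projection of rank one.

By functional calculus, $B_e$ therefore contains arbitrarily many pairwise orthogonal positive contractions whose images under $\sigma$ have norm $1$. If we take enough of them, then one, say $b_0$, satisfies $\varphi(r^*b_0^2r)<\delta$ for all $r\in R$. Excising $\varphi$, we next find a positive contraction $c\in A$ with $\varphi(c)=1$ and
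\[
ca_i^*aa_jc\approx\varphi(a_i^*aa_j)c^2\quad(a\in F),\qquad\|b_0rc\|^2<2\delta\quad(r\in R).
\]

Apply $(*)$ to $(b_0-1+\delta)_+$ and $(c-1+\delta)_+$, and normalize the resulting $b_1$ to have norm $1$. Choose continuous functions $g,g'\colon[0,1]\to[0,1]$ vanishing near $0$, with $gg'=g'$ and $g'(1)=1$. Put $h=g(b_1)$ and $h'=g'(b_1)$. Since $b_1\precsim(c-1+\delta)_+$, there is $x\in(c-1+\delta)_+^{1/2}A$ with $x^*x=h^2$. We have $eh\approx h\approx b_0h$ and $cx\approx x$. Consequently, $y_i=d_ih$ and $x_i=a_ix$ satisfy
\[
y_i^*by_j\approx\chi(d_i^*bd_j)h^2,\qquad x_i^*ax_j\approx\varphi(a_i^*aa_j)h^2,\qquad y_i^*bx_j\approx hb_0(d_i^*ba_j)cx\approx0.
\]
Taking $\delta$ small completes Step 1.

\emph{Step 2.} We rotate $y_jh'$ to $x_jh'$ by a unitary that almost commutes with $B$. Let $\lambda\colon B\to\mathbb B(L)$ be the minimal Stinespring dilation of $\psi|_B$, so that $\psi(b)_{ij}=\langle\lambda(b)\xi_j,\xi_i\rangle$. Represent $A^\omega$ faithfully on a Hilbert space $H$, and let $K=\overline{hH}$. By \eqref{eq:three}, the formulas
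\[
W(e_1\otimes\lambda(b)\xi_j\otimes h\eta)=by_j\eta,\qquad W(e_2\otimes\lambda(b)\xi_j\otimes h\eta)=bx_j\eta
\]
define an isometry $W\colon\C^2\otimes L\otimes K\to H$ with $bW=W(1\otimes\lambda(b)\otimes1)$ for $b\in B$.

If $k$ is the rank one operator $\langle\,\cdot\,,\lambda(b')\xi_j\rangle\lambda(b)\xi_i$, then
\[
W(e_{21}\otimes k\otimes h^2)W^*=bx_iy_j^*b'^*\in A^\omega.
\]
So this operator lies in $A^\omega$ for every compact $k$. For self-adjoint compact $k$ we obtain a unitary
\[
u=\exp\big(\tfrac{\pi}{2}\,W((e_{21}-e_{12})\otimes k\otimes h^2)W^*\big)\in A^\omega
\]
with $\|[u,b]\|\leq2\|[k,\lambda(b)]\|$ for $b\in B$.

The convex hull of the finite rank projections fixing $\xi_1,\ldots,\xi_n$ contains an approximate unit of $\K(L)$ that is quasicentral for $\lambda(B)$ \cite{Arv77}. We can thus choose $k$ with $k\xi_j=\xi_j$ for all $j$, and so that $u$ commutes with a given finite subset of $B$ as closely as we wish. The operator $k\otimes h^2$ fixes $\xi_j\otimes h'\eta$ for every $\eta\in H$, whence $uy_jh'=x_jh'$. Therefore
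\begin{equation}\label{eq:rotated}
(uy_ih'u^*)^*a(uy_jh'u^*)=\psi(a)_{ij}(uh'u^*)^2\qquad(a\in A).
\end{equation}

\emph{Step 3.} For fixed $\psi$, $F$, and $\epsilon$, consider the set of $\phi\in\Orb(B,A)$ such that the inequalities of Definition \ref{def:excise} can be met in $\phi(B)$. It is open. Lifting \eqref{eq:rotated} shows that its closure contains the inclusion map. The hypotheses of the proposition pass to $vBv^*\subset A$ for every $v\in U(A)$, so the set is dense.

Intersect these sets over a dense sequence of maps $\psi$ for each $n$, over the finite subsets $F$ of a countable dense subset of $A$ containing $1$, and over rational $\epsilon$. Since $1\in F$ bounds the norms of the $y_i$, each $\phi$ in the intersection excises every map in these sequences. Pointwise limits of excised maps are excised, so we are done.
\end{proof}

\begin{theorem}\label{thm:simple}
Let $B\subset A$ be separable, simple, and infinite dimensional. Suppose that for every nonzero $c\in A_+$ there is a nonzero $b\in B_+$ with $b\precsim c$. This holds if $A$ has strict comparison or is purely infinite. Then the following are true for generic $\phi\in\Orb(B,A)$:
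\begin{enumerate}[(i)]
\item Every ucp map from $A$ to a matrix algebra is $\phi(B)$-excised.
\item The inclusion $\phi(B)\subset A$ is C*-irreducible.
\item If $B$ is purely infinite, then $\phi(B)\subset(A,\rho)$ is selfless for every state $\rho$.
\end{enumerate}
\end{theorem}

\begin{proof}
The hypothesis is clear if $A$ is purely infinite. Suppose that $A$ has strict comparison. For every $m$, the algebra $B$ contains $m$ pairwise orthogonal, Cuntz equivalent, nonzero positive elements. Any one of them, $b$, has $d_\tau(b)\leq1/m$ for all quasitracial states $\tau$ on $A$. Since $\inf_\tau d_\tau(c)>0$ by simplicity, $b\precsim c$ for large $m$.

(i) We verify $(*)$ for arbitrary irreducible representations of $A$ and $B$. Let $b\in B_+$ and $c\in A_+$ be nonzero. Choose a nonzero $b'\in B_+$ with $b'\precsim c$, and a nonzero $w\in b'Bb$. Then $b_1=w^*w$ lies in $\overline{bBb}$, and $b_1\precsim b'\precsim c$. So Proposition \ref{prop:excision} applies. We deduce (ii) and (iii) from (i), writing $B$ for $\phi(B)$.

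(ii) Let $B\subset C\subset A$, and let $J$ be a nonzero ideal of $C$. Choose $a\in J$ and a state $\psi$ on $A$ with $\psi(a)=1$. By (i), there are $y\in B$ and $h\in B_+$ of norm $1$ with $\|y^*ay-h^2\|<1$. Hence the quotient map $C\to C/J$ is not isometric on $B$. Since $B$ is simple, $1\in J$.

(iii) We argue as in \cite[Theorem~2.7]{HKEPR}. Let $y,h\in B$ be as in Definition \ref{def:excise} for $\rho$, a finite set $F\ni1$, and $\epsilon>0$. By pure infiniteness, there is $r\in B$ with $\|r\|\leq2$ and $r^*h^2r=1$. There are also isometries $S_1,S_2,\ldots\in B$ with orthogonal ranges. The elements $yrS_i$ satisfy \eqref{eq:toeplitz} on $F$ up to $4\epsilon$. Thus \eqref{eq:toeplitz} has an exact solution in $B^\omega$, and Lemma \ref{lem:criterion} applies.
\end{proof}

\begin{theorem}\label{thm:selfless}
Let $B\subset A$ be separable selfless C*-algebras, with $B$ nuclear or purely infinite. Then, for generic $\phi\in\Orb(B,A)$, the inclusion $\phi(B)\subset(A,\rho)$ is selfless for some state $\rho$.
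\end{theorem}

\begin{proof}
If $B$ is purely infinite, then $A$ has no trace and is purely infinite by (S2). Theorem \ref{thm:simple} (iii) then applies. Otherwise $B$ is nuclear, and it is selfless with respect to its unique trace. By (S2) and (S3), this trace extends to a state for which $A$ is selfless. Now apply Theorem \ref{thm:nuclear} with $A_0=A$.
\end{proof}

\section{Injective envelopes and nuclear embeddings}\label{sec:injective}

Let us recall from \cite{Ham79} that $I(A)$ is an injective C*-algebra containing $A$; in particular, it is an AW*-algebra. It is \emph{rigid}: the only ucp map $I(A)\to I(A)$ fixing $A$ is the identity. It is \emph{essential}: a ucp map on $I(A)$ is completely isometric as soon as its restriction to $A$ is. If $A\subset B\subset I(A)$, then $I(B)=I(A)$.

\begin{lemma}\label{lem:essential}
Let $B\subset A$. Suppose that, for every $m$, a matrix $[a_{kl}]\in M_m(A)$ is positive whenever $[\psi(a_{kl})]\geq0$ for all $B$-excised $\psi$. Then there is a *-isomorphism $I(A)\to I(B)$ that fixes $B$.
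\end{lemma}

\begin{proof}
By injectivity, there are ucp maps $\Phi\colon I(A)\to I(B)$ and $\Psi\colon I(B)\to I(A)$ fixing $B$. Rigidity gives $\Phi\Psi=\mathrm{id}$, so $\Phi$ is surjective.

Suppose that $[a_{kl}]\in M_m(A)$ and $[\Phi(a_{kl})]\geq0$. Let $\psi\colon A\to M_n$ be $B$-excised, and choose $y_i$ and $h$ for $F=\{a_{kl}\}$ and $\epsilon>0$. As $\Phi$ is a $B$-bimodule map,
\[
\|y_i^*\Phi(a_{kl})y_j-\psi(a_{kl})_{ij}h^2\|<\epsilon.
\]
Apply a state of $I(B)$ that takes the value $1$ on $h^2$. This shows that $[\psi(a_{kl})]$ is entrywise within $\epsilon$ of a positive matrix. Hence $[\psi(a_{kl})]\geq0$ for all such $\psi$, and so $[a_{kl}]\geq0$.

Thus $\Phi|_A$ is a unital complete order embedding. By essentiality, $\Phi$ is a complete order isomorphism, and therefore a *-isomorphism.
\end{proof}

With Theorems \ref{thm:simple} and \ref{thm:selfless}, this completes the proof of Theorem \ref{thm:main2}. In particular, the copy of $\cZ$ in Theorem \ref{thm:main1} can be chosen so that $\cZ\subset A\subset I(\cZ)$.

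\begin{corollary}\label{cor:unique}
All separable, simple, infinite dimensional unital C*-algebras have isomorphic injective envelopes.
\end{corollary}

\begin{proof}
If $A$ is such an algebra, then $A\otimes\cO_2$ is simple and purely infinite. Applying Theorem \ref{thm:main2} (ii) to both tensor factors gives $I(A)\cong I(A\otimes\cO_2)\cong I(\cO_2)$.
\end{proof}

We turn to Ozawa's conjecture. We use Kirchberg's theorems that every separable exact C*-algebra embeds in $\cO_2$ \cite{KP00}, and that exact C*-algebras are locally reflexive and have exact quotients \cite[Chapter~9]{BO08}. For simple algebras, the conjecture follows at once from the first of these and Theorem \ref{thm:main2} (ii). The other cases need two lemmas.

\begin{lemma}\label{lem:compacts}
Let $H$ be a separable Hilbert space, and let $\K(H)\subset A\subset\mathbb B(H)$ with $A$ separable and exact. Then $A$ is contained in a separable nuclear C*-subalgebra of $\mathbb B(H)$.
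\end{lemma}

\begin{proof}
We may assume that $H$ is infinite dimensional. We refer to \cite{Bla98} for K-homology. We first claim that, for $D$ separable and exact, every class $\beta\in K^j(D)$ is pulled back from a separable nuclear C*-algebra along a possibly nonunital *-homomorphism.

Let $j=0$. Represent $\beta$ by a pair $(\pi_0,\pi_1)$ of possibly nonunital representations that agree modulo $\K$. Embed $D\oplus\C$ in $\cO_2$, and fix a representation $\lambda$ of $\cO_2$ on a separable Hilbert space. Add $\lambda|_D$ to both $\pi_0$ and $\pi_1$. By Voiculescu's theorem \cite[Section~1.7]{BO08}, after a unitary conjugation both take values in $\lambda(\cO_2)+\K$. So $(\pi_0,\pi_1)$ maps $D$ into
\[
\{(x,y):x,y\in\lambda(\cO_2)+\K,\ x-y\in\K\}.
\]
This C*-algebra is nuclear, and its two coordinate maps define a class that pulls back to $\beta$.

Let $j=1$, and let $\alpha\in K^1(C(\T))$ be the Toeplitz class. By the even case, $\beta\times\alpha=\gamma_0^*(\beta_0)$ for some $\gamma_0\colon D\otimes C(\T)\to N_0$ with $N_0$ separable and nuclear. The Bott projection $p\in M_2(C(\T^2))$ pairs with $\alpha\times\alpha$ to give $\pm1$. Hence the map
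\[
D\to N_0\otimes C(\T)\otimes M_2,\qquad d\mapsto(\gamma_0\otimes\mathrm{id})(d\otimes p),
\]
pulls $\beta_0\times\alpha$ back to $\pm\beta$. This proves the claim.

Now let $D=A/\K(H)$, an exact subalgebra of the Calkin algebra $Q$. Since $A$ is locally reflexive and $\K(H)$ is nuclear, the quotient map $A\to D$ has a ucp section \cite{EH85}. The inclusion $D\subset Q$ thus defines a class $\beta\in K^1(D)$. By the claim, $\beta=\gamma^*(\beta')$ for some $\gamma\colon D\to N_1$ with $N_1$ separable and nuclear. Replacing $N_1$ by $\gamma(1)N_1\gamma(1)\oplus\cO_2$, we may assume that $\gamma$ is unital and injective.

Represent $\beta'$ by a unital embedding $\theta\colon N_1\to Q$. Then $\theta\gamma$ and the inclusion $D\subset Q$ are unital embeddings with the same class. By Voiculescu's theorem, they are conjugate by a unitary $v\in Q$. Hence $D\subset v\theta(N_1)v^*$. The preimage of $v\theta(N_1)v^*$ in $\mathbb B(H)$ is separable and nuclear, and it contains $A$.
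\end{proof}

Recall that a C*-algebra is \emph{antiliminal} if it has no nonzero commutative hereditary subalgebra.

\begin{lemma}\label{lem:field}
Let $A$ be separable and antiliminal. There is a separable central subalgebra $C(X)\subset I(A)$ such that $B=C^*(A,C(X))$ is a continuous field over $X$ with the following property. For a dense set of $x\in X$, the fibre $B_x$ has a faithful irreducible representation whose image contains no nonzero compact operator.
\end{lemma}

\begin{proof}
Let $C(\Omega)$ be the centre of $I(A)$. For $a\in I(A)$ and $w\in\Omega$, put
\[
\nu_a(w)=\inf\{\|za\|:z\in C(\Omega)\text{ a projection},\ z(w)=1\}.
\]
This is the norm of $a$ in the fibre of $I(A)$ at $w$. Let $z_t$ be the central support of $(|a|-t)_+$. Then $\nu_a\geq t$ where $z_t=1$, and $\nu_a\leq t$ where $z_t=0$. So $\nu_a$ is continuous.

By a countable iteration, we find a separable $C(X)\subset C(\Omega)$ that contains $\nu_b$ for every $b\in B:=C^*(A,C(X))$. The norm of the image $b(x)$ of $b$ in $B_x$ is then $\nu_b(x)$. Thus $B$ is a continuous field, and $A$ maps onto each fibre. We record two facts about ideals $J$ of $A$, writing $J^\perp$ for the annihilator of $J$ in $A$.

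\begin{enumerate}
\item[Fact 1:] At each $x\in X$, at least one of $J$ and $J^\perp$ vanishes.
\item[Fact 2:] If $J$ is essential, then the points where $J$ does not vanish form a dense open subset of $X$.
\end{enumerate}

To prove them, let $z$ be the support projection of $J$ in $I(A)$. It commutes with the unitaries of $A$, so it is central, by rigidity applied to $\Ad(2z-1)$. Fact 1 follows from $(1-z)J=0=zJ^\perp$. If $J$ is essential, then multiplication by $z$ is injective on $A$, so $z=1$ by essentiality. Hence no nonzero $f\in C(X)$ annihilates $J$, which gives Fact 2.

Let $\mathcal D$ consist of the elements $(a'-\epsilon)_+$, with $a'$ in a countable dense subset of $A_+$ and $\epsilon>0$ rational. If $a\in A_+$ and $\|a-a'\|<\epsilon$, then $(a'-\epsilon)_+=r^*ar$ for some $r\in A$. Therefore, whenever $a\in A_+$ and $a(x)\neq0$, there is $d\in\mathcal D$ of the form $r^*ar$ with $d(x)\neq0$.

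For $d\in\mathcal D$, let $J_d$ be the ideal generated by $d$. Let $J_d'$ be the ideal generated by the commutators of elements of $\overline{dAd}$. We claim that the ideals
\begin{equation}\label{eq:ideals}
J_dJ_e+J_d^\perp+J_e^\perp,\qquad J_d'+J_d^\perp\qquad(d,e\in\mathcal D)
\end{equation}
are essential. Indeed, let $J$ be a nonzero ideal with $J\cap J_d^\perp=0$, so that $JJ_d\neq0$. If also $J\cap J_e^\perp=0$, then $JJ_dJ_e\neq0$. This handles the first ideal. For the second, $\overline{dJd}$ is a nonzero hereditary subalgebra and so is noncommutative; thus $J\cap J_d'\neq0$.

By Fact 2 and Baire's theorem, there is a dense set of points $x$ at which none of the ideals \eqref{eq:ideals} vanishes. Fix such an $x$. If $B_x$ were not prime, there would be $d,e\in\mathcal D$, both nonzero at $x$, with $J_dJ_e$ vanishing at $x$. By Fact 1, the first ideal in \eqref{eq:ideals} would then vanish at $x$. So $B_x$ is prime. Being separable, it has a faithful irreducible representation $\sigma$.

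If $\sigma(B_x)$ contained a nonzero compact operator, then $\sigma(d(x))$ would have rank one for some $d\in\mathcal D$. Then $J_d'$ would vanish at $x$, and so would $J_d^\perp$ by Fact 1. This contradicts the choice of $x$.
\end{proof}

\begin{theorem}\label{thm:ozawa}
Let $A$ be a separable exact C*-algebra that is prime or antiliminal. Then there is a separable nuclear C*-algebra $N$ with $A\subset N\subset I(A)$. If $A$ is antiliminal, one can take $N\cong C(X)\otimes\cO_2$ with $X$ compact and metrizable. If $A$ is both prime and antiliminal, one can take $N\cong\cO_2$.
\end{theorem}

\begin{proof}
Suppose first that $A$ is prime, and let $\sigma$ be a faithful irreducible representation on $H$. If $\sigma(A)$ contains a nonzero compact operator, then it contains $\K(H)$, and $I(A)=\mathbb B(H)$ \cite{Ham79}. Lemma \ref{lem:compacts} settles this case.

Otherwise, embed $A$ in $\cO_2$. Condition $(*)$ holds for $A\subset\cO_2$ by pure infiniteness. Proposition \ref{prop:excision} and Lemma \ref{lem:essential} give an embedding $\phi\colon A\to\cO_2$ that extends to a *-isomorphism $I(A)\to I(\cO_2)$. Let $N$ be the preimage of $\cO_2$.

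Suppose now that $A$ is antiliminal, and let $X$ and $B$ be as in Lemma \ref{lem:field}. The algebra $B$ is exact, being a quotient of $C(X)\otimes A$. By the theorem of Blanchard and Kirchberg \cite[Theorem~A.1]{Bla97}, a unital separable continuous field over $X$ that is exact as a C*-algebra embeds unitally and $C(X)$-linearly in $C(X)\otimes\cO_2$. So we may regard $B$ as a subalgebra of $C(X)\otimes\cO_2$.

Choose a countable dense set $X_0$ of points as in Lemma \ref{lem:field}, and fix $x\in X_0$. Let $\sigma$ be the corresponding irreducible representation of $B$. Let $\pi$ be evaluation at $x$ followed by an irreducible representation of $\cO_2$. Then $\ker\sigma=C_0(X\setminus\{x\})B\subset\ker\pi$.

To check $(*)$, let $b$ and $c$ be positive and nonzero at $x$. Choose $r\in\cO_2$ with $r^*c(x)r=1$. Then $r^*cr$ is invertible on a neighbourhood of $x$. Let $f\in C(X)_+$ be supported in this neighbourhood, with $f(x)=1$. The element $fb\in\overline{bBb}$ is nonzero, and $fb\precsim f\precsim c$.

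By Proposition \ref{prop:excision}, there is an embedding $\phi\colon B\to C(X)\otimes\cO_2$ such that every matrix valued ucp map factoring through evaluation at a point of $X_0$ is $\phi(B)$-excised. These maps determine the matrix order, since $X_0$ is dense. By Lemma \ref{lem:essential}, $\phi$ extends to a *-isomorphism from $I(B)=I(A)$ onto $I(C(X)\otimes\cO_2)$. Let $N$ be the preimage of $C(X)\otimes\cO_2$.
\end{proof}

The theorem also holds for nonunital $A$. Indeed, passing to the unitization preserves exactness, primeness, and antiliminality, and it does not change the injective envelope.

\end{document}
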